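\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\hh}{\mathfrak h}
\newcommand{\UU}{\mathcal U}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Comm}{\operatorname{Comm}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sm}{\smallsetminus}

\title{Finite orbits in homogeneous spaces and arithmeticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Lambda$ be a lattice in a real simple Lie group $G$. We prove that if a Zariski dense subgroup of $G$ has infinitely many finite orbits in $G/\Lambda$, then $\Lambda$ is arithmetic. It follows that every Zariski dense subgroup of a non-arithmetic lattice has a discrete commensurator. We also prove a superrigidity theorem for rank one lattices, which removes the compatibility hypothesis from the theorem of Bader, Fisher, Miller and Stover and extends it to all non-elementary subgroups.
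\end{abstract}

\maketitle

\section{Introduction}

This paper applies an equidistribution theorem of Benoist and Quint \cite{BQ} to a question in which no random walk appears: deciding whether a lattice is arithmetic.

\subsection{Motivation and principal results}
Our main result is the following.

\begin{thm}\label{thm:arith}
Let $G$ be a connected noncompact simple real Lie group with trivial center, $\Lambda$ a lattice in $G$, $X=G/\Lambda$, and $\Gamma$ a Zariski dense subgroup of $G$. If $\Gamma$ has infinitely many finite orbits in $X$, then $\Lambda$ is arithmetic.
\end{thm}

Zariski density refers to the real algebraic group $\Ad(G)$. The orbit of $g\Lambda$ is \emph{finite} exactly when $\Gamma\cap g\Lambda g^{-1}$ has finite index in $\Gamma$. The \emph{commensurator} $\Comm(\Gamma)$ is the group of $g\in G$ such that $\Gamma\cap g\Gamma g^{-1}$ has finite index in both $\Gamma$ and $g\Gamma g^{-1}$. The group $\Gamma$ may have infinite covolume and need not be finitely generated.

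When $\Gamma=\Lambda$, Theorem \ref{thm:arith} is the commensurator criterion of Margulis \cite{Ma}. As far as we know, it was open whenever $\Gamma$ is not a lattice. The statement is sharp: if $\Lambda$ is arithmetic and $\Gamma$ has one finite orbit, Hecke correspondences produce infinitely many. In higher rank all lattices are arithmetic \cite{Ma}, so the content is in rank one. Results of the same flavor were proved by Gutkin, Hubert and Schmidt \cite{GHS} for translation surfaces, and by Cantat and Dujardin \cite{CD} for projective surfaces.

\begin{cor}\label{cor:comm}
Let $G$ and $\Lambda$ be as in Theorem \ref{thm:arith}, with $\Lambda$ non-arithmetic.
\begin{itemize}
\item[a)] For every Zariski dense subgroup $\Gamma$ of $\Lambda$, the group $\Comm(\Gamma)\cap\Lambda$ has finite index in $\Comm(\Gamma)$. In particular $\Comm(\Gamma)$ is discrete.
\item[b)] Let $L$ be the limit set of a Zariski dense convex cocompact subgroup of $G$ which is not a lattice. The translates of $L$ which are limit sets of convex cocompact subgroups of $\Lambda$ form finitely many $\Lambda$-orbits.
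\end{itemize}
\end{cor}

Greenberg \cite{Gr} and Shalom asked whether a discrete Zariski dense subgroup with non-discrete commensurator must be an arithmetic lattice. Point a) answers this for all subgroups of non-arithmetic lattices. The answer was known when the limit set is not the whole boundary, for finitely generated Kleinian groups \cite{Gr,LLR,Mj}, and for normal subgroups of lattices \cite{KM,FMvL}. We do not settle the question for subgroups of arithmetic lattices.

Point b) is a counterpart, for fractal limit sets, of the finiteness of maximal totally geodesic submanifolds in non-arithmetic manifolds. That finiteness is due to Bader, Fisher, Miller and Stover \cite{BFMS1,BFMS2}, Margulis and Mohammadi \cite{MM}, and Baldi and Ullmo \cite{BU}.

We deduce Theorem \ref{thm:arith} from a superrigidity theorem.

\begin{thm}\label{thm:super}
Let $G$ and $\Lambda$ be as above, with $G$ of real rank one, and let $\Gamma$ be a non-elementary subgroup of $G$. Let $F$ be a local field of characteristic zero, $\bH$ a connected adjoint $F$-simple group, and $\rho:\Lambda\to H=\bH(F)$ a morphism with unbounded Zariski dense image. Let $V$ be an irreducible representation of $\bH$ over $F$, and $0<j<\dim V$.

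If the flat bundle $(G\times\Gr_j(V))/\Lambda$ carries a $\Gamma$-invariant probability measure which projects to the Haar measure of $X$, then $\rho$ extends to a continuous morphism $G\to H$.
\end{thm}

Here $\Gr_j(V)$ is the Grassmannian of $j$-dimensional subspaces. The lattice acts by $(g,W)\lambda=(g\lambda,\rho(\lambda)^{-1}W)$, and $G$ acts by left translation on the first factor. A subgroup is \emph{non-elementary} if it contains two loxodromic elements with no common fixed point at infinity. Zariski dense subgroups are non-elementary. This hypothesis cannot be weakened: an elementary subgroup has amenable closure, and so always preserves such a measure.

Theorem \ref{thm:super} was proved in \cite{BFMS1,BFMS2} when $\Gamma$ is a connected noncompact simple subgroup and the pair $(F,\bH)$ satisfies a condition called \emph{compatibility}. For complex hyperbolic lattices, the target $\mathrm{PU}(n,1)$ was treated separately, by incidence geometry. Theorem \ref{thm:super} has no condition on the target, so it is new for connected $\Gamma$ as well.

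\begin{cor}\label{cor:rich}
Let $G,\Lambda,\Gamma,\rho,V,j$ be as in the first paragraph of Theorem \ref{thm:super}.
\begin{itemize}
\item[a)] Suppose that $\Gamma$ is closed, and that a sequence of orbits $\Gamma g_i\Lambda\subset X$ carry $\Gamma$-invariant probability measures converging to the Haar measure. If each group $\rho(\Lambda\cap g_i^{-1}\Gamma g_i)$ is bounded or is not Zariski dense, then $\rho$ extends to $G$.
\item[b)] Suppose that $\Gamma$ is Zariski dense and that $\rho$ does not extend to $G$. Then there is a finite subset of $X$ over which lie all the $\Gamma$-invariant probability measures on $(G\times\Gr_j(V))/\Lambda$.
\end{itemize}
\end{cor}

Representations which send infinitely many totally geodesic subgroups into proper algebraic subgroups, as in a), were studied by Baldi, Miller, Stover and Ullmo \cite{BMSU}. They call them \emph{rich}, and prove superrigidity under additional hypotheses.

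\subsection{Strategy}
The overall plan is that of \cite{BFMS1,MM}. Closed orbits in $X$ are lifted to a flat bundle, a limit of the lifts gives an invariant measure above the Haar measure, and this measure forces a Galois conjugate of $\Lambda$ to extend to $G$. In those papers the limit is identified by Ratner's theorem. Here $\Gamma$ may contain no unipotent element, and we use instead the equidistribution of finite orbits, which Benoist and Quint obtained from their exponential drift. We quote this result (Theorem \ref{thm:BQ}).

One step in the proof of Theorem \ref{thm:super} resembles the drift. One takes two points, changes their distance by an exponential factor using the group, and compares the values of a measurable function at these points by Lusin's theorem. A limit subspace of a random matrix product controls the direction. Here the functions are sections of a flat bundle. This step shows that an invariant hyperplane $W(g)$ must contain the limit subspace attached to a boundary point.

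By $\Gamma$-invariance, $W(g)$ then contains the subspaces attached to a whole $\Gamma$-orbit of boundary points. Spans and intersections of these subspaces yield a functional equation for a boundary map $T$: its value at one point is an analytic function of its values at finitely many other points, which can be moved freely. This equation is the main new ingredient, and it replaces compatibility. By a method of J\'arai \cite{Ja}, it implies that $T$ is continuous, and then smooth. We finally expand a microscopic neighborhood of a point to macroscopic size. The Taylor remainder disappears in the limit, so $T$ is rational and $\rho$ extends.

One more difficulty arises in Theorem \ref{thm:arith}. The stabilizers of the finite orbits are Zariski dense, so their Galois conjugates preserve no subspace. We therefore lift the orbits to a principal bundle. If the lifts escape to infinity, they produce an invariant measure on a Grassmannian bundle. If they do not, they produce a section, which we study using the commuting elements argument of Margulis.

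The proof gives no bound on the number of finite orbits.

\subsection{Structure of the paper}
Chapter 2 fixes notation and recalls the limit subspaces. Chapter 3 confines them to invariant hyperplanes. In Chapter 4 we establish the functional equation and the regularity of its solution. Theorem \ref{thm:super} is proved in Chapter 5 and Theorem \ref{thm:arith} in Chapter 6. The remaining corollaries are deduced in Chapter 7.

\section{Flat bundles}
{\em This chapter gathers the classical facts about lattices and their boundaries that will be used.}

\subsection{Notations}\label{sub:not}
{\em The notation below is in force until the end of Chapter 5.}

Let $G,\Lambda,\Gamma,F,\bH,H,\rho$ be as in Theorem \ref{thm:super}, and let $\nu_0$ be the Haar probability measure on $X$. Representations are $F$-rational representations of $\bH$, equipped with a norm. If $V$ is a nontrivial representation, then $H$ is a closed subgroup of $\SL(V)$, so $\rho(\Lambda)$ is unbounded in $\SL(V)$. If moreover $V$ is irreducible, then $\rho(\Lambda)$ preserves no finite union of nonzero proper subspaces, because $\bH$ is connected.

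We use the following facts, for which we refer to \cite{Zi,Ma}.

Every loxodromic element acts on $(X,\nu_0)$ as a mixing transformation. In particular $\Gamma$ is ergodic. Hence, if a $\Gamma$-invariant measure on a bundle over $X$ projects to $\nu_0$, its restriction to any $\Gamma$-invariant subset projects to a multiple of $\nu_0$.

For a minimal parabolic subgroup $P$, the space $Z=P\backslash G$ is a sphere of positive dimension, on which $\Lambda$ acts minimally and ergodically. Since $G$ has rank one, $P$ has two orbits in $Z$, a point and its complement. Therefore
\begin{equation}\label{eq:subm}
\text{for } s\in G\sm P,\ \text{the map } P\to Z,\ p\mapsto Psp, \text{ is a submersion.}
\end{equation}

Finally, $\Lambda$ is finitely generated and Zariski dense in $G$.

\subsection{Equivariant maps}
{\em We view sections of flat bundles as functions on $G$.}

Let $Y$ be a space on which $H$ acts. A measurable map $s:G\to Y$ is \emph{equivariant} if $s(g\lambda)=\rho(\lambda)^{-1}s(g)$ for every $\lambda\in\Lambda$ and almost every $g$. For a subgroup $S$ of $G$, it is \emph{$S$-invariant} if $s(hg)=s(g)$ for every $h\in S$ and almost every $g$. A $P$-invariant map is also regarded as a map on $Z$.

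Lusin's theorem will be used in the following form.

\begin{lem}\label{lem:lusin}
Let $G$ act smoothly on a manifold $M$, let $\kappa$ be an absolutely continuous probability measure on $M$, and let $s$ be a measurable map from $M$ to a compact metric space. Then the translate of $s$ by $g\in G$ depends continuously on $g$ for convergence in $\kappa$-measure.
\end{lem}

\begin{proof}
We may assume that $\kappa$ has compact support. For $g$ in a compact set, the measures $g_*\kappa$ are uniformly absolutely continuous. By Lusin's theorem there is thus a compact set $K$, on which $s$ is uniformly continuous, and to which all these measures give mass close to $1$. The claim follows.
\end{proof}

\subsection{Limit subspaces}
{\em We attach a subspace of $V$ to almost every boundary point.}

Let $V$ be a nontrivial irreducible representation. Let $r$ be the smallest rank of a nonzero element in the closure of $F\rho(\Lambda)$ in $\End(V)$. Since $\rho(\Lambda)$ is unbounded in $\SL(V)$, we have $r<\dim V$.

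\begin{lem}\label{lem:limit}
For every minimal parabolic subgroup $P$, there is an equivariant $P$-invariant map $U:G\to\Gr_r(V)$.
\end{lem}

\begin{proof}
There is a probability measure $\mu$ on $\Lambda$, with full support, whose Poisson boundary is $G/P$ with a measure in the Lebesgue class \cite{Fu,LS}. Let $(b_n)$ be independent with law $\mu$. By strong irreducibility, there is almost surely a subspace $V_b$ of dimension $r$ which is the image of every nonzero limit of scalar multiples of $\rho(b_1\cdots b_n)$. This consequence of the martingale convergence theorem is due to Furstenberg. See \cite[\S4.2]{BQbook}, where no moment condition is required.

The subspace $V_b$ depends only on the asymptotic behavior of the trajectory. It therefore defines a map $\psi:G/P\to\Gr_r(V)$ with $\psi(\lambda\xi)=\rho(\lambda)\psi(\xi)$. Put $U(g)=\psi(g^{-1}P)$.
\end{proof}

\section{The dynamics in the fibers}
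{\em We show here that an invariant measure on a flat bundle confines the limit subspaces to an invariant family of hyperplanes.}

From now until the end of the proof of Theorem \ref{thm:super}, we assume that its hypothesis holds. We replace $\Gamma$ by the subgroup generated by two loxodromic elements with no common fixed point. Then $\Gamma$ is countable, and all its orbits in the boundary are infinite.

\begin{prop}\label{prop:hyper}
There are a nontrivial irreducible representation $V$, a minimal parabolic subgroup $P$, and equivariant maps
$$U:G\to\Gr_r(V),\qquad W_0:G\to\Gr_{\dim V-1}(V),$$
such that $U$ is $P$-invariant, $W_0$ is $\Gamma$-invariant, and $U(g)\subset W_0(g)$ for almost every $g$.
\end{prop}

The proof occupies the three sections of this chapter.

\subsection{The direction of the holonomy}\label{sub:dir}
{\em Along a loxodromic element, the holonomy pushes all vectors towards the limit subspace.}

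Fix a nontrivial irreducible representation $V$ and a loxodromic element $\gamma\in\Gamma$. Put
$$N=\{u\in G:\gamma^nu\gamma^{-n}\to e\},\qquad P=\{p\in G:(\gamma^{-n}p\gamma^{n})_{n\ge0}\text{ is bounded}\}.$$
Then $P$ is a minimal parabolic subgroup containing $\gamma$. For every $g$, the map $u\mapsto Pug$ is a diffeomorphism from $N$ onto the complement of a point in $Z$. Let $U$ be given by Lemma \ref{lem:limit} for this $P$.

Let $\Omega\subset G$ be a Borel fundamental domain for $\Lambda$, with its Haar probability measure. For $g\in\Omega$ and $n\in\Z$, let $\lambda_n\in\Lambda$ be the element for which $g_n=\gamma^ng\lambda_n$ is in $\Omega$, and put $c_n(g)=\rho(\lambda_n)^{-1}$. The map $g\mapsto g_n$ preserves the measure, and $c_{-n}(g_n)=c_n(g)^{-1}$. For an equivariant map $s$ and $h\in G$, we have almost surely
\begin{equation}\label{eq:coc}
s(hg_n)=c_n(g)\,s(h\gamma^ng).
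\end{equation}
We regard $g$ as a random element of $\Omega$, and write $[c]$ for the class of $c$ in the compact space $\PP(\End V)$.

\begin{lem}\label{lem:drift}
Let $([\pi],U')$ be a limit in law of $([c_n(g)],U(g_n))$ along a sequence $n\to+\infty$. Then $\im\pi=U'$ almost surely. In particular, $\|c_n(g)\|\to\infty$ in probability.
\end{lem}

\begin{proof}
Let $u_1,u_2,\dots$ be random elements of $N$, independent of each other and of $g$, with a common law equivalent to Haar measure. The essential span of $U$ on $Z$ is a nonzero $\rho(\Lambda)$-invariant subspace, so it equals $V$. Hence the subspaces $U_i=U(u_ig)$ almost surely span $V$.

Consider the two points $g_n$ and $u_{i,n}g_n$, where $u_{i,n}=\gamma^nu_i\gamma^{-n}$. Their distance tends to $0$, and $g_n$ has the law of $g$. By Lemma \ref{lem:lusin}, the distance between $U(g_n)$ and $U(u_{i,n}g_n)$ tends to $0$ in probability. On the other hand, by \eqref{eq:coc} and since $\gamma\in P$,
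$$U(u_{i,n}g_n)=c_n(g)\,U(\gamma^nu_ig)=c_n(g)\,U_i.$$

Pass to a subsequence along which $([c_n(g)],U(g_n),(U_i)_{i\ge1})$ converges in law. In the limit $\pi U_i\subset U'$ for every $i$, and therefore $\im\pi\subset U'$. The rank of $\pi$ is at least $r=\dim U'$, so equality holds.

Every such $\pi$ is thus singular. Since $\det c_n(g)=1$, the last assertion follows.
\end{proof}

\subsection{From measures to hyperplanes}
{\em We replace the invariant measure by an invariant section.}

\begin{lem}\label{lem:line}
There are a nontrivial irreducible representation $V$ and an equivariant $\Gamma$-invariant map $W_0:G\to\Gr_{\dim V-1}(V)$.
\end{lem}

\begin{proof}
We begin with the representation $V$ of Theorem \ref{thm:super}. Embed $\Gr_j(V)$ in $\PP(\bigwedge^jV)$. No point of $\Gr_j(V)$ is fixed by $H$, so each has a nonzero projection to some nontrivial irreducible summand of $\bigwedge^jV$. We restrict the measure to a $\Gamma$-invariant set of positive measure on which one fixed projection is nonzero. Replacing $V$ by this summand, we may assume $j=1$. By disintegration, we obtain an equivariant $\Gamma$-invariant map $g\mapsto\eta_g$ from $G$ to the probability measures on $\PP(V)$.

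We claim that $\eta_g$ almost surely gives positive mass to a proper subspace. By \eqref{eq:coc} we have $\eta_{g_n}=c_n(g)_*\eta_g$. Let $([\pi],\eta,\eta')$ be a limit in law of $([c_n(g)],\eta_g,\eta_{g_n})$. Both $\eta$ and $\eta'$ have the law of $\eta_g$, and $\pi$ is singular by Lemma \ref{lem:drift}. Either $\eta$ charges $\PP(\ker\pi)$, or $\eta'=\pi_*\eta$ is carried by $\PP(\im\pi)$. So the claim holds with positive probability, and then almost surely by ergodicity.

Let $i$ be the least dimension of a subspace charged by $\eta_g$. Distinct subspaces of dimension $i$ meet in $\eta_g$-null sets. Hence the largest mass of such a subspace is attained, by finitely many subspaces $E_1,\dots,E_l$. By ergodicity, $i$ and $l$ are almost surely constant. The product of the lines $\bigwedge^iE_1,\dots,\bigwedge^iE_l$ is a line in $\mathrm{Sym}^l(\bigwedge^iV)$, and it defines an equivariant $\Gamma$-invariant map.

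This line is not fixed by $H$, for otherwise $H$ would permute $E_1,\dots,E_l$. By ergodicity again, its projection to some nontrivial irreducible summand $V_1$ is almost surely a line. The annihilator of this line is the required hyperplane, in $V=V_1^*$.
\end{proof}

\subsection{The invariant hyperplane contains the limit subspace}
{\em An invariant linear form cannot be expanded both in the future and in the past.}

\begin{proof}[Proof of Proposition \ref{prop:hyper}]
Take $V$ and $W_0$ from Lemma \ref{lem:line}, and use the notation of \S\ref{sub:dir} for this $V$. For $g\in\Omega$, choose measurably a linear form $f_g$ of norm $1$ with kernel $W_0(g)$. By \eqref{eq:coc} and $\Gamma$-invariance, there are nonzero scalars $t_n(g)$ with
$$f_{g_n}\circ c_n(g)=t_n(g)f_g .$$
We have $t_{-n}(g_n)=t_n(g)^{-1}$, so $|t_{-n}|$ and $|t_n|^{-1}$ have the same law.

The condition $U(g)\subset W_0(g)$ is invariant under $\gamma$, so it has probability $0$ or $1$. Suppose that the probability is $0$. Let $([\pi],U',f')$ be a limit in law of $([c_n(g)],U(g_n),f_{g_n})$. The pair $(U',f')$ has the law of $(U(g),f_g)$, so $f'$ is almost surely nonzero on $U'$. By Lemma \ref{lem:drift}, $f'\circ\pi\neq0$ almost surely. Thus the ratio $|t_n(g)|/\|c_n(g)\|$ is bounded away from $0$ in probability, and $|t_n|\to\infty$ in probability as $n\to+\infty$.

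The same reasoning applies to $\gamma^{-1}$, with its own parabolic subgroup and its own map $U$. If the inclusion also failed there, we would have $|t_{-n}|\to\infty$ in probability. This is impossible, since $|t_{-n}|$ has the law of $|t_n|^{-1}$. So the inclusion holds almost surely for $\gamma$ or for $\gamma^{-1}$.
\end{proof}

\section{Regularity of the boundary map}
{\em This chapter is the core of the paper. We enlarge $U$ to a map $T$ which satisfies a functional equation, and we deduce that $T$ is smooth.}

We keep $V,P,U,W_0$ as in Proposition \ref{prop:hyper}.

\subsection{The functional equation}
{\em The value of $T$ at a boundary point can be recovered from its values at other points.}

\begin{prop}\label{prop:eq}
There are an integer $0<d<\dim V$, an equivariant $P$-invariant map $T:G\to\Gr_d(V)$, a finite set $S\subset\Gamma\sm P$, an integer $M\ge1$, an open subset $\UU$ of $\Gr_d(V)^{S\times\{1,\dots,M\}}$, and an $F$-analytic map $\Phi:\UU\to\Gr_d(V)$, with the following property. For $g\in G$ and $p=(p_1,\dots,p_M)\in P^M$, put
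$$t(g,p)=\big(T(sp_ig)\big)_{s\in S,\ 1\le i\le M}.$$
Then the set where $t(g,p)\in\UU$ has positive measure, and almost everywhere on this set
\begin{equation}\label{eq:func}
T(g)=\Phi(t(g,p)).
\end{equation}
\end{prop}

\begin{proof}
Let $T(g)$ be the largest subspace contained in $W_0(pg)$ for almost every $p\in P$. The map $T$ is equivariant and $P$-invariant. By Fubini's theorem, $U(g)\subset T(g)\subset W_0(g)$ almost everywhere. The dimension $d$ of $T(g)$ is almost surely constant, because $\Lambda$ is ergodic on $Z$, and $0<d<\dim V$.

Put
$$W(g)=\sum_{\gamma\in\Gamma}T(\gamma g).$$
This map is equivariant and $\Gamma$-invariant, so its dimension $w$ is almost surely constant. We have $T(g)\subset W(g)\subset W_0(g)$. Consequently $T(g)$ is also the largest subspace contained in $W(pg)$ for almost every $p\in P$.

We next check that, almost everywhere,
\begin{equation}\label{eq:span}
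W(g)=\sum_{\gamma\in\Gamma\sm P}T(\gamma g).
\end{equation}
Given $\varepsilon>0$, there is a finite set $S'\subset\Gamma$ such that $W(g)=\sum_{s\in S'}T(sg)$ for $g\Lambda$ outside a set of measure $\varepsilon$. The boundary point fixed by $P$ has an infinite $\Gamma$-orbit, so there is $\gamma_0\in\Gamma$ with $S'\gamma_0\cap P=\emptyset$. Then $W(g)=W(\gamma_0g)=\sum_{s\in S'\gamma_0}T(sg)$ outside a set of measure $\varepsilon$. This proves \eqref{eq:span}.

Let $p_1,p_2,\dots$ be independent elements of $P$ with a common law equivalent to Haar measure. As long as $W(p_1g)\cap\dots\cap W(p_ig)$ is strictly larger than $T(g)$, the next subspace cuts it down with positive probability. So these intersections are almost surely equal to $T(g)$ for $i$ large. In view of \eqref{eq:span}, we can choose $M$, and then a finite set $S\subset\Gamma\sm P$, such that
$$\sum_{s\in S}T(sp_ig)=W(p_ig)\quad(1\le i\le M),\qquad\bigcap_{i=1}^MW(p_ig)=T(g)$$
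on a set of $(g,p)$ of positive measure. Choose a value $t^0$ of $t$ on this set, all of whose neighborhoods have a preimage of positive measure.

We now define $\Phi$ near $t^0$. Choose bases of the subspaces $t_{s,i}$ which depend analytically on $t$. For each $i$, select among these vectors $w$ which form, at $t=t^0$, a basis of $\sum_st^0_{s,i}$. Let $W_i(t)$ be their span. Choose analytic bases of the annihilators of the $W_i(t)$, and select among these linear forms $\dim V-d$ which are independent at $t^0$. Let $\Phi(t)$ be their common kernel. On a small neighborhood $\UU$ of $t^0$, the spaces $W_i(t)$ have dimension $w$, and $\Phi$ is an analytic map into $\Gr_d(V)$.

For almost every $(g,p)$ with $t=t(g,p)\in\UU$, we have $W_i(t)\subset W(p_ig)$. These two spaces have the same dimension, so they are equal, and they contain $T(g)$. Hence $T(g)\subset\Phi(t)$, and equality holds by dimension.
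\end{proof}

\subsection{Continuity}
{\em Averaging the equation over $p$ shows that $T$ is continuous. This already excludes non-archimedean fields.}

\begin{lem}\label{lem:cont}
The map $T$ agrees almost everywhere with a continuous map $Z\to\Gr_d(V)$, and $F$ is $\R$ or $\C$.
\end{lem}

\begin{proof}
Let $\kappa$ be a probability measure on $P^M$ equivalent to Haar measure. Let $\chi\ge0$ be a continuous function with compact support in $\UU$ such that $\chi\circ t$ is not almost everywhere zero. For a continuous real function $\varphi$ on $\Gr_d(V)$, equation \eqref{eq:func} gives, for almost every $g$,
$$\varphi(T(g))\int\chi(t(g,p))\,d\kappa(p)=\int\chi(t(g,p))\,\varphi\big(\Phi(t(g,p))\big)\,d\kappa(p).$$

By \eqref{eq:subm}, each of the points $Psp_i$ has an absolutely continuous law on $Z$. So both integrals are defined for every $g\in G$. By Lemma \ref{lem:lusin}, they are continuous functions of $g$. The first is positive on a nonempty open set. Letting $\varphi$ run over a countable family which separates points, we see that $T$ agrees almost everywhere with a continuous map on this open set, hence on a nonempty open subset of $Z$. The $\Lambda$-translates of this subset cover $Z$, and the first assertion follows by equivariance.

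The continuous map $T$ is not constant, since $\rho(\Lambda)$ is irreducible. As $Z$ is connected, $\Gr_d(V)$ is not totally disconnected. So $F$ is archimedean.
\end{proof}

From now on $T$ denotes the continuous version. Equivariance then holds everywhere, and \eqref{eq:func} holds on the whole nonempty open set where $t(g,p)\in\UU$.

\subsection{Smoothness}
{\em The same averaging gains one derivative at a time.}

\begin{prop}\label{prop:smooth}
The map $T:Z\to\Gr_d(V)$ is of class $C^\infty$.
\end{prop}

We use the following lemma. It belongs to J\'arai's regularity theory for functional equations \cite{Ja}, and we include a proof of the form we need.

\begin{lem}\label{lem:jarai}
Let $Z$ be a compact connected Riemannian manifold and $f:Z\to\R^a$ a continuous map. Suppose that for each $z_0\in Z$ there is an identity
$$f(z)=\Phi\big(f(\phi_1(z,y)),\dots,f(\phi_l(z,y))\big),$$
valid for $(z,y)$ near a point $(z_0,y_0)$ of $Z\times\R^b$. Here $\Phi$ and the $Z$-valued maps $\phi_i$ are smooth, and each $y\mapsto\phi_i(z_0,y)$ is a submersion at $y_0$. Then $f$ is smooth.
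\end{lem}

\begin{proof}
Let $\chi$ be a smooth probability density supported close to $y_0$. By the submersion hypothesis, we can take $\phi_i(z,y)$ as part of the coordinates of $y$, smoothly in $z$. So, for $z$ near $z_0$ and any bounded measurable function $h$,
\begin{equation}\label{eq:kernel}
\int A(z,y)\,h(\phi_i(z,y))\,\chi(y)\,dy=\int K(z,v)\,h(v)\,dv .
\end{equation}
The kernel $K$ has compact support in $v$. It is smooth if $A$ is smooth, and Lipschitz if $A$ is Lipschitz. The left-hand side has the same regularity in $z$.

We first show that $f$ is Lipschitz. Let $\omega$ be its modulus of continuity. Since $Z$ is a geodesic space, $\omega(C\delta)\le(C+1)\,\omega(\delta)$. Write $\Phi=\Phi_0+R$, where $\Phi_0$ is the differential of $\Phi$ at the point $(f(\phi_i(z_0,y_0)))_i$. By shrinking the neighborhoods of $z_0$ and $y_0$, we can make the Lipschitz constant of $R$ on the relevant values as small as we like. Meanwhile the Lipschitz constants of the $\phi_i$ stay bounded.

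Integrate the identity against $\chi$. By \eqref{eq:kernel}, the contribution of $\Phi_0$ is a smooth function of $z$. If the neighborhoods are small enough, the contribution of $R$ varies by at most $\frac12\omega(\delta)$ between two points at distance at most $\delta$. Covering $Z$ by finitely many such neighborhoods, we obtain
$$\omega(\delta)\le C\delta+\tfrac12\,\omega(\delta)$$
for all small $\delta$. Hence $f$ is Lipschitz.

Now let $q\ge1$, and suppose that the derivatives of $f$ of order at most $q-1$ exist and are Lipschitz. Then $D^qf$ exists almost everywhere and is bounded. In local coordinates, differentiate the identity $q$ times with respect to $z$. Since the $\phi_i$ are submersions, the chain rule applies for almost every $(z,y)$, and gives
$$D^qf(z)=\sum_iA_i(z,y)\,(D^qf)(\phi_i(z,y))+B(z,y).$$
The coefficients $A_i$ and $B$ involve only derivatives of $f$ of order at most $q-1$, so they are Lipschitz. Integrating against $\chi$ and using \eqref{eq:kernel}, we find that $D^qf$ agrees almost everywhere with a Lipschitz function. We conclude by induction on $q$.
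\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:smooth}]
Embed $\Gr_d(V)$ as a submanifold of a Euclidean space, and extend $\Phi$ smoothly using a tubular neighborhood. Suppose that $t(g_0,p^0)\in\UU$. Choose a smooth local section $z\mapsto g(z)$ of $G\to Z$ through $g_0$. Then \eqref{eq:func} is an identity as in Lemma \ref{lem:jarai} at $z_0=Pg_0$, with $y=p$ and
$$\phi_{s,i}(z,p)=Psp_i\,g(z).$$
The submersion hypothesis is \eqref{eq:subm}.

Such points $z_0$ form a nonempty open set. The relation $T(z)=\rho(\lambda)^{-1}T(z\lambda^{-1})$ transports the identity to the $\Lambda$-translates of this set, which cover $Z$. So Lemma \ref{lem:jarai} applies.
\end{proof}

\section{Superrigidity}
{\em We complete the proof of Theorem \ref{thm:super} and deduce Corollary \ref{cor:rich}(a).}

\subsection{From smooth to rational}
{\em We expand a small neighborhood of a boundary point by an exponential factor, and keep track of the Taylor expansion of $T$.}

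\begin{lem}\label{lem:rat}
On a dense open subset of $Z$, the map $T$ is a rational map of real algebraic varieties.
\end{lem}

\begin{proof}
Let $N$ be the unipotent radical of a parabolic subgroup opposite to $P$. We identify $N$ with its Lie algebra. Choose a loxodromic element $\lambda\in\Lambda$, and $g\in G$ such that $a=g\lambda g^{-1}$ belongs to $P$, normalizes $N$ and contracts it. Conjugation by $a^n$ is a linear map of $N$, of norm $O(e^{-cn})$ for some $c>0$. By $P$-invariance and equivariance, for every $u\in N$,
\begin{equation}\label{eq:zoom}
T(ug)=T(a^nua^{-n}\,g\lambda^n)=\rho(\lambda)^{-n}\,T(a^nua^{-n}g).
\end{equation}

We regard $T$ as a map into $\PP(\bigwedge^dV)$. Near $u=e$, lift $u\mapsto T(ug)$ to a smooth nonvanishing map into $\bigwedge^dV$, and let $Q$ be its Taylor polynomial of order $m$. For fixed $u$, the distance between $T(a^nua^{-n}g)$ and $[Q(a^nua^{-n})]$ is $O(e^{-cmn})$. The projective transformation $\rho(\lambda)^{-n}$ has Lipschitz constant at most $C^n$, for some $C$ independent of $m$. We choose $m$ with $e^{cm}>C$. Then \eqref{eq:zoom} gives
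$$T(ug)=\lim_{n\to\infty}[Q_n(u)],\qquad\text{where } Q_n(u)=\rho(\lambda)^{-n}Q(a^nua^{-n}).$$

The $Q_n$ are polynomial maps of degree at most $m$. After normalization, a subsequence converges to a nonzero polynomial map $Q_\infty$. We then have $T(ug)=[Q_\infty(u)]$ whenever $Q_\infty(u)\ne0$.
\end{proof}

\subsection{Extension of the representation}
{\em The last step is the classical one from the proof of Margulis' superrigidity theorem \cite{Ma,Zi}.}

\begin{proof}[Proof of Theorem \ref{thm:super}]
By Lemmas \ref{lem:cont} and \ref{lem:rat}, the graph of $T$ is the closure of the graph of a rational map, so it is semialgebraic. Hence
$$R=\{(g,h)\in G\times H:\ T(zg)=h^{-1}T(z)\text{ for all }z\in Z\}$$
is a closed semialgebraic subgroup of $G\times H$. It contains the graph of $\rho$.

The projection of $R$ to $G$ is a semialgebraic subgroup containing $\Lambda$. It is infinite, so it has positive dimension. Its Lie algebra is normalized by $\Lambda$, and is therefore an ideal. So this projection is equal to $G$.

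The kernel of $R\to G$ consists of the elements of $H$ which fix every $T(z)$. Its Zariski closure in $\bH$ is normalized by $\rho(\Lambda)$, so it is a normal $F$-subgroup. It is not $\bH$, because $V$ is irreducible. Since $\bH$ is adjoint and $F$-simple, it is trivial.

Thus $R$ is the closed graph of a morphism $G\to H$. This morphism is continuous and extends $\rho$.
\end{proof}

\subsection{Rich representations}
{\em We lift closed orbits to a Grassmannian bundle and pass to the limit.}

\begin{proof}[Proof of Corollary \ref{cor:rich}(a)]
Let $\hh$ be the adjoint representation of $\bH$, which is irreducible over $F$. Put $\Delta_i=\Lambda\cap g_i^{-1}\Gamma g_i$. If $\rho(\Delta_i)$ is bounded, it preserves a probability measure on $\PP(\hh)$. Otherwise the Lie algebra of its Zariski closure is a nonzero proper subspace of $\hh$, which it preserves. After passing to a subsequence, there are therefore an integer $0<j<\dim\hh$ and $\rho(\Delta_i)$-invariant probability measures $\eta_i$ on $\Gr_j(\hh)$.

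The image of $\delta_{\gamma g_i}\otimes\eta_i$ in $(G\times\Gr_j(\hh))/\Lambda$ depends only on the point $\gamma g_i\Lambda$. Integrating it over the orbit $\Gamma g_i\Lambda$ gives a $\Gamma$-invariant probability measure on the bundle. The fibers are compact and the projections converge to $\nu_0$. So a subsequence converges to a $\Gamma$-invariant probability measure above $\nu_0$, and Theorem \ref{thm:super} applies.
\end{proof}

\section{Finite orbits and arithmeticity}
{\em In this chapter we prove Theorem \ref{thm:arith}.}

\subsection{Equidistribution and Galois conjugates}\label{sub:gal}
{\em We state the two results that we quote, and reduce the theorem to an extension problem.}

\begin{thm}[{Benoist--Quint \cite[Cor.~1.2]{BQ}}]\label{thm:BQ}
Let $G,\Lambda,X$ be as in Theorem \ref{thm:arith}, and let $\Gamma$ be a Zariski dense subgroup of $G$.
\begin{itemize}
\item[a)] The Haar measure $\nu_0$ is the only $\Gamma$-invariant probability measure on $X$ without atoms.
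\item[b)] The uniform probability measures on pairwise distinct finite $\Gamma$-orbits converge to $\nu_0$.
\end{itemize}
\end{thm}

Write $G$ as the identity component of $\bG(K)$, where $K$ is $\R$ or $\C$ and $\bG$ is an absolutely simple adjoint $K$-group. Let $k\subset K$ be the field generated by the traces of the elements $\Ad(\lambda)$, $\lambda\in\Lambda$. By a theorem of Vinberg \cite{Vi}, $\bG$ has a $k$-structure for which $\Lambda\subset\bG(k)$. An embedding $\sigma$ of $k$ in a local field $F$ induces a morphism $\sigma:\bG(k)\to\bG^\sigma(F)$, which preserves Zariski density.

\begin{prop}[Margulis]\label{prop:crit}
Suppose that, for every embedding $\sigma$ of $k$ in a local field $F$ such that $\sigma(\Lambda)$ is unbounded, the morphism $\sigma|_\Lambda$ extends to a continuous morphism $G\to\bG^\sigma(F)$. Then $\Lambda$ is arithmetic.
\end{prop}

This is the way arithmeticity is deduced from superrigidity in \cite[Ch.~IX]{Ma} and \cite[\S6.1]{Zi}, and the rank plays no role in it. We recall the outline. Since $G$ is connected, $\sigma(\Lambda)$ is bounded whenever $F$ is non-archimedean. As $\Lambda$ is finitely generated, $k$ is then a number field, and a finite index subgroup of $\Lambda$ consists of integral points. An archimedean extension preserves adjoint traces up to complex conjugation. So $\sigma(\Lambda)$ is bounded at every archimedean place other than the given one, and $\bG$ is compact at these places.

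Assume now the hypothesis of Theorem \ref{thm:arith}. By Margulis' arithmeticity theorem, we may suppose that $G$ has rank one. We replace $\Gamma$ by a conjugate of the stabilizer of a point in a finite orbit. In this way we may suppose that $\Gamma\subset\Lambda$.

Fix $\sigma:k\to F$ such that $\sigma(\Lambda)$ is unbounded. Put $\bH=\bG^\sigma$, $H=\bH(F)$ and $\rho=\sigma|_\Lambda$. We must show that $\rho$ extends to $G$.

\begin{lem}\label{lem:ratpt}
If the $\Gamma$-orbit of $g\Lambda$ is finite, then $g\in\bG(k)$.
\end{lem}

\begin{proof}
The group $\Gamma\cap g\Lambda g^{-1}$ is Zariski dense and lies in $\bG(k)$. Conjugation by $g^{-1}$ maps it into $\bG(k)$. So this inner automorphism is defined over $k$. Since $\bG$ is adjoint, $g\in\bG(k)$.
\end{proof}

\subsection{The principal bundle}
{\em We treat the case in which the lifted orbits do not escape to infinity.}

Let $Y=(G\times H)/\Lambda$, where $(g,h)\lambda=(g\lambda,h\rho(\lambda))$. The group $\Gamma$ acts on $Y$ by
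\begin{equation}\label{eq:act}
\gamma(g,h)=(\gamma g,\sigma(\gamma)h).
\end{equation}

\begin{prop}\label{prop:princ}
Suppose that $\sigma(\Gamma)$ is unbounded, and that $Y$ carries a $\Gamma$-invariant probability measure which projects to $\nu_0$. Then $\rho$ extends to $G$.
\end{prop}

We will use twice the following lemma, which goes back to Furstenberg.

\begin{lem}\label{lem:bdd}
If a group of linear transformations of a finite-dimensional $F$-vector space preserves a probability measure, then it is bounded on the span of the support.
\end{lem}

\begin{proof}
We may assume that the support spans the space. If the group contains an unbounded sequence $h_n$, we may assume that $[h_n]$ converges to some $[\pi]$. Then $h_nv\to\infty$ for every $v\notin\ker\pi$. An invariant probability measure must therefore be carried by $\ker\pi$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:princ}]
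We view $H$ inside the vector space $\End(\hh)$ by the adjoint representation. Disintegration gives probability measures $\eta_g$ on $H$ with $\eta_{\gamma g\lambda}=\sigma(\gamma)\,\eta_g\,\rho(\lambda)$.

We first show that the $\eta_g$ are Dirac masses. Choose $g\Lambda$ with law $\nu_0$, and then $h,h'$ independently with law $\eta_g$. The law of $hh'^{-1}$ is well defined, and it is invariant under conjugation by $\sigma(\Gamma)$. The span of its support is $\bH$-invariant, by Zariski density, and $\sigma(\Gamma)$ is bounded on it, by Lemma \ref{lem:bdd}. Since $\sigma(\Gamma)$ is unbounded in $H$, this representation of $\bH$ is trivial. So $hh'^{-1}$ is central, and $h=h'$. We thus have a measurable map $\varphi:G\to H$ with
$$\varphi(\gamma g\lambda)=\sigma(\gamma)\,\varphi(g)\,\rho(\lambda).$$

For $z\in G$ and $x=g\Lambda$, put $D_z(x)=\varphi(zg)\varphi(g)^{-1}$. Let $G_0$ be the set of $z$ for which $D_z$ is almost everywhere constant. It is a subgroup, since $D_{zz'}(x)=D_z(z'x)D_{z'}(x)$. It is closed, since by Lusin's theorem $z\mapsto D_z$ is continuous for convergence in measure. It contains $\Gamma$.

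Let $\gamma\in\Gamma$ be loxodromic, and let $z$ commute with $\gamma$. Then
$$D_z(\gamma x)=\sigma(\gamma)D_z(x)\sigma(\gamma)^{-1}.$$
By Lemma \ref{lem:bdd}, conjugation by $\sigma(\gamma)$ preserves a norm on the span of the essential values of $D_z$. For this norm, the function $\|D_z(x)-D_z(x')\|$ on $X\times X$ is invariant under the diagonal action of $\gamma$. Since $\gamma$ is mixing, it is almost everywhere constant. It takes arbitrarily small values with positive probability, so it vanishes. Hence $z\in G_0$.

The centralizer of $\gamma$ contains a one-parameter subgroup, so the Lie algebra of $G_0$ is nonzero. It is normalized by the Zariski dense group $\Gamma$. Therefore $G_0=G$.

The value $\theta(z)$ of $D_z$ now defines a continuous morphism $\theta:G\to H$. There is $h_0\in H$ such that $\varphi(g)=\theta(g)h_0$ almost everywhere. It follows that $\rho(\lambda)=h_0^{-1}\theta(\lambda)h_0$ for every $\lambda\in\Lambda$.
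\end{proof}

\subsection{Lifting the finite orbits}
{\em We combine the equidistribution theorem with the two extension criteria.}

\begin{proof}[Proof of Theorem \ref{thm:arith}]
We keep the notation of \S\ref{sub:gal}. Let $\Gamma g_i\Lambda$ be pairwise distinct finite orbits. They equidistribute by Theorem \ref{thm:BQ}(b), and $g_i\in\bG(k)$ by Lemma \ref{lem:ratpt}.

Suppose first that $\sigma(\Gamma)$ is bounded. Then each group $\rho(\Lambda\cap g_i^{-1}\Gamma g_i)$ is contained in the bounded group $\sigma(g_i)^{-1}\sigma(\Gamma)\sigma(g_i)$. So $\rho$ extends, by Corollary \ref{cor:rich}(a).

Suppose now that $\sigma(\Gamma)$ is unbounded. Let $y_i\in Y$ be the class of $(g_i,\sigma(g_i))$. If $\gamma\in\Gamma$ and $\gamma g_i=g_i\lambda$ with $\lambda\in\Lambda$, then $\sigma(\gamma)\sigma(g_i)=\sigma(g_i)\rho(\lambda)$, so $\gamma$ fixes $y_i$. Thus the orbit $\Gamma y_i$ is finite, and it projects bijectively onto $\Gamma g_i\Lambda$.

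Let $\overline H$ be the closure of $H$ in $\PP(\End\hh)$. Since $H$ is closed in $\mathrm{PGL}(\hh)$, the set $\overline H\sm H$ consists of classes of singular endomorphisms. Formula \eqref{eq:act} extends to the bundle $\overline Y=(G\times\overline H)/\Lambda$, whose fibers are compact. A subsequence of the uniform measures on the orbits $\Gamma y_i$ converges to a $\Gamma$-invariant probability measure $\eta$ on $\overline Y$, which projects to $\nu_0$.

If $\eta(Y)=1$, then $\rho$ extends by Proposition \ref{prop:princ}.

Otherwise there is $0<j<\dim\hh$ such that the set of classes of pairs $(g,[\pi])$ with $\dim\ker\pi=j$ has positive measure. This set is $\Gamma$-invariant, so the restriction of $\eta$ to it projects to a positive multiple of $\nu_0$. We have
$$\ker\big(\sigma(\gamma)\,\pi\,\rho(\lambda)\big)=\rho(\lambda)^{-1}\ker\pi .$$
Hence the map $(g,[\pi])\mapsto(g,\ker\pi)$ sends this restriction to a $\Gamma$-invariant measure on $(G\times\Gr_j(\hh))/\Lambda$. So $\rho$ extends, by Theorem \ref{thm:super}.

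In all cases $\rho$ extends to $G$. By Proposition \ref{prop:crit}, $\Lambda$ is arithmetic.
\end{proof}

\section{Applications}
{\em We deduce the remaining corollaries.}

\subsection{Commensurators and limit sets}
{\em Both assertions amount to counting finite orbits.}

\begin{proof}[Proof of Corollary \ref{cor:comm}]
a) For $g\in\Comm(\Gamma)$, the group $\Gamma\cap g\Lambda g^{-1}$ contains $\Gamma\cap g\Gamma g^{-1}$, so $g\Lambda$ has a finite $\Gamma$-orbit. By Theorem \ref{thm:arith} there are only finitely many such points in $X$. Thus the orbit of the base point of $X$ under $\Comm(\Gamma)$ is finite. Its stabilizer is $\Comm(\Gamma)\cap\Lambda$.

b) Since $\Lambda$ is non-arithmetic, $G$ has rank one. Let $\Gamma$ be the stabilizer of $L$ in $G$. It is closed and Zariski dense. It is not equal to $G$, because $L$ is not the whole boundary. So it is discrete.

Suppose that $g^{-1}L$ is the limit set of a convex cocompact subgroup $\Delta$ of $\Lambda$. Then $g\Delta g^{-1}$ is a subgroup of $\Gamma$. It acts cocompactly on the convex hull of $L$, on which $\Gamma$ acts properly. It therefore has finite index in $\Gamma$, and $g\Lambda$ has a finite $\Gamma$-orbit. By Theorem \ref{thm:arith} there are finitely many such points $g\Lambda$. Each of them determines the $\Lambda$-orbit of $g^{-1}L$.
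\end{proof}

\subsection{Invariant measures on flat bundles}
{\em For a Zariski dense group, Theorem \ref{thm:super} completes the classification of Benoist and Quint.}

\begin{proof}[Proof of Corollary \ref{cor:rich}(b)]
Let $\eta$ be a $\Gamma$-invariant probability measure on the bundle, and $\nu$ its projection to $X$. The set of atoms of $\nu$ is a union of finite $\Gamma$-orbits. By Theorem \ref{thm:BQ}(a), the restriction of $\eta$ to the part of the bundle above the complement of this set projects to a multiple of $\nu_0$. This multiple is zero, by Theorem \ref{thm:super}. So $\eta$ lies above finite orbits.

Suppose that infinitely many finite orbits had a $\Gamma$-invariant probability measure above them. By Theorem \ref{thm:BQ}(b), a limit of these measures would be a $\Gamma$-invariant probability measure projecting to $\nu_0$. This again contradicts Theorem \ref{thm:super}.
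\end{proof}

\end{document}
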